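\documentclass[a4paper, 11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hm}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\pf}[1]{\langle\!\langle #1 \rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
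\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Non-rational homogeneous spaces with connected stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
	A long-standing question asks whether the quotient of a connected linear algebraic group by a connected closed subgroup, over an algebraically closed field, is always a rational variety. We show that the answer is negative in every characteristic other than $2$. For large even $m$, the groups $\SO_m \times \SO_m$ and $\Spin_m \times \Spin_m$ contain a connected semisimple subgroup for which the quotient is not even retract rational. The obstruction is an unramified cohomology class of degree three, detected by Weyl-invariant quadratic forms on the cocharacter lattice.
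\end{abstract}

{\scriptsize
	\begin{tabular}{ll}
		\textbf{MSC (2020)} & Primary 14E08; Secondary 14M17, 11E72 \\
		\textbf{Keywords} & homogeneous space, rationality, unramified cohomology
	\end{tabular}}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Let $H$ be a connected linear algebraic group over an algebraically closed field $k$, and let $G \subset H$ be a closed subgroup. The variety $H$ is rational, so $H/G$ is unirational. When $G$ is finite, $H/G$ need not be rational: this follows from Saltman's counterexamples \cite{Sa84} to Noether's problem. The connected case is an old problem, discussed for instance in \cite{CK06, CS07, CZ17}.

\textbf{Question}. If $G$ is connected, must $H/G$ be rational, or at least stably rational?

The earlier results known to us all point towards a positive answer. Chin and Zhang \cite{CZ17} proved rationality when $G$ is solvable, and in characteristic zero when $\dim H/G \leq 10$. Still in characteristic zero, the unramified Brauer group of $H/G$, which detects Saltman's examples, vanishes for connected $G$. This is due to Bogomolov \cite{Bo89} for simply connected $H$, and to Borovoi--Demarche--Harari \cite{BDH13} in general. The next obstruction is unramified cohomology in degree three. For $H = \SL_n$, Merkurjev \cite{Me16b} showed that it has no odd torsion, and Baek \cite{Ba18, Ba21} showed that it vanishes for large families of reductive $G$.

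In this note we show that the obstruction in degree three can be nonzero for other groups $H$.

\subsection{Main results and strategy}
Assume $\mathrm{char}(k) \neq 2$. We prove the following.
\begin{itemize}
	\item Let $H$ be $\SO_m \times \SO_m$ or $\Spin_m \times \Spin_m$, with $m$ even and sufficiently large. There is a connected semisimple subgroup $G \subset H$, isomorphic to $\SL_2^{63}/\mu_2^6$, such that
	\[ \Hm^3_{\nr}(k(H/G), \Z/2) \neq 0. \]
	Thus $H/G$ is not rational, stably rational or retract rational (Theorem \ref{thm:main} and Corollary \ref{cor:examples}).
	\item With four factors in $H$ instead of two, one can take $G \simeq \SL_2^{15}/\mu_2^4$ (Corollary \ref{cor:examples}).
	\item Over $\CC$, the integral Hodge conjecture in codimension two fails on every smooth projective model of these varieties (Corollary \ref{cor:Hodge}).
\end{itemize}

Our starting point is an argument of W.-W.~Li \cite{Li25} on covering groups. The central $\mathbf{K}_2$-extensions of Brylinski--Deligne \cite{BD01} are governed by Weyl-invariant quadratic forms on the cocharacter lattice. For a simple orthogonal or symplectic group, such a form is a multiple of the trace form, and so it has no cross terms between orthogonal blocks. Li deduces that the extension becomes an external Baer sum on a product of blocks.

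The same quadratic forms govern the invariants of torsors with values in $\Hm^3$, and we apply the block computation there. We choose $G$ so that a $G$-torsor yields quaternion algebras $D_a$ indexed by an $\F_2$-vector space $A$, with Brauer classes additive in $a$. Each subspace $U \subset A$ of dimension at least $3$ gives a block diagonal representation of $G$, hence an invariant $\xi_U$ of degree three. Its quadratic form is a sum of one term per block, which makes the relations among such invariants easy to determine. Every orthogonal factor of $H$ then imposes one relation of our choice over $k(H/G)$, and no unintended relations appear.

It remains to choose the relations. For a discrete valuation $v$, let $A_v \subset A$ be the subspace of those $a$ for which $D_a$ is unramified. We show that $\xi_U$ can ramify at $v$ only if $U \cap A_v$ is a line. Take $A = U_1 \oplus U_2$. The spaces $A$, $U_1$, $U_2$ cannot all meet $A_v$ in a line. Therefore, once the two relations
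\[ \xi_A = \xi_{U_1} = \xi_{U_2} \]
are imposed, their common value is unramified everywhere.

Several ingredients come from earlier work. Producing an unramified class by equating classes without common ramification is the method of Artin--Mumford \cite{AM72}, as developed by Colliot-Th\'el\`ene--Ojanguren \cite{CO89} and Peyre \cite{Pe93}. The Witt class underlying $\xi_U$ was studied by Sivatski \cite{Si14} and Chapman--Gilat--Vishne \cite{CGV17}. Degree three invariants of tuples of algebras with linear relations were determined by Merkurjev \cite{Me16c}, and we claim no novelty for Proposition \ref{prop:independence}. Our contribution is the residue criterion and its use on homogeneous spaces.

Our examples need at least two simple factors in $H$. They do not settle the question for simple $H$, and in particular for $H = \SL_n$, which is Noether's problem for connected groups.

\subsection{Layout}
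The facts we need about Witt rings and unramified cohomology are collected in \S\ref{sec:forms}. Weyl-invariant forms enter in \S\ref{sec:Weyl}. The stabilizers and their invariants are introduced in \S\ref{sec:groups}, and the residues are computed in \S\ref{sec:residues}. The main theorem is proved in \S\ref{sec:counterexamples}, and \S\ref{sec:cycles} contains the application to algebraic cycles.

\subsection{Notation and conventions}
Throughout, $k$ is algebraically closed with $\mathrm{char}(k) \neq 2$. Groups are smooth and affine over $k$. Other fields are extensions of $k$, so $-1$ is always a square.

We write $\Hm^n(K) := \Hm^n(K, \Z/2)$ for Galois cohomology, and $(x) \in \Hm^1(K)$ for the class of $x \in K^\times$. The class of a quaternion algebra $D$ in $\Hm^2(K)$ is $[D]$.

The Witt ring $W(K)$ is an $\F_2$-algebra. The $n$-th power $I^n(K)$ of its fundamental ideal is additively generated by the Pfister forms $\pf{x_1, \ldots, x_n} := \bigotimes_i \langle 1, x_i \rangle$.

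The groups $\SO_m$ and $\Spin_m$ are those of the hyperbolic form of even dimension $m$. For a vector space $U$ we put $U^\bullet := U \smallsetminus \{0\}$.

\section{Quadratic forms and unramified cohomology}\label{sec:forms}
Let $v$ be a discrete valuation of rank one on $K$, trivial on $k$, with residue field $\kappa$. The completion of $K$ is isomorphic to $\kappa(\!(t)\!)$, and
\begin{equation}\label{eqn:Laurent}
	\Hm^n(\kappa(\!(t)\!))= \Hm^n(\kappa) \oplus \big( (t) \cup \Hm^{n-1}(\kappa) \big).
\end{equation}
The second component defines the residue map $\partial_v: \Hm^n(K) \to \Hm^{n-1}(\kappa)$.

\begin{definition}[see \cite{CO89}]
	The group $\Hm^n_{\nr}(K) \subset \Hm^n(K)$ is the intersection of the kernels of all these $\partial_v$.
\end{definition}

If a $k$-variety $X$ is stably rational, or more generally retract rational, then $\Hm^n_{\nr}(k(X)) = 0$ for all $n \geq 1$; see \cite{CO89} and \cite{Me08}.

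We shall use the following classical theorems.
\begin{enumerate}
	\item[(Q1)] For $n \leq 3$ there are homomorphisms $e_n: I^n(K) \to \Hm^n(K)$, functorial in $K$ and trivial on $I^{n+1}(K)$, which send $\pf{x_1, \ldots, x_n}$ to $(x_1) \cup \cdots \cup (x_n)$. The case $n = 3$ is due to Arason \cite{Ar75}. By Merkurjev's theorem, $\ker e_2 = I^3(K)$; see \cite{EKM08}.
	\item[(Q2)] A nonzero anisotropic form in $I^3(K)$ has dimension at least $8$. If its dimension is $8$, it is similar to a Pfister form, and it becomes hyperbolic over its own function field (Arason--Pfister; see \cite{EKM08}).
	\item[(Q3)] Let $K(q)$ be the function field of the quadric of an anisotropic form $q$. The map $\Hm^3(K) \to \Hm^3(K(q))$ is injective if $\dim q > 8$. Its kernel is $\{0, e_3(q)\}$ if $q$ is similar to a $3$-fold Pfister form \cite[Satz 5.6]{Ar75}.
	\item[(Q4)] The map $\Hm^3(K) \to \Hm^3(K, \Q/\Z(2))$ is injective, by the Merkurjev--Suslin theorem \cite{MS82}.
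\end{enumerate}

A $\Spin_m$-torsor $P$ over $K$ determines an $m$-dimensional quadratic form $q_P$ with trivial discriminant and trivial Clifford invariant. Thus $q_P \in I^3(K)$. Conversely, every $m$-dimensional form in $I^3(K)$ arises in this way.

The next lemma is a special case of a theorem of Rost \cite[Part 2, \S 9]{GMS03}. We include the short proof.

\begin{lemma}\label{lem:kernel}
	Let $P$ be a $\Spin_m$-torsor over $K$, with $m \geq 8$. The kernel of $\Hm^3(K) \to \Hm^3(K(P))$ is $\{0, e_3(q_P)\}$.
\end{lemma}
\begin{proof}
	The torsor becomes trivial over $K(P)$, so $e_3(q_P)$ lies in the kernel.

	For the converse, let $K = K_0 \subset \cdots \subset K_h$ be the generic splitting tower of $q_P$. That is, $K_{i+1} = K_i(q_i)$ where $q_i \neq 0$ is the anisotropic part of $q_P$ over $K_i$, and $q_P$ is hyperbolic over $K_h$. By (Q2), $\dim q_i > 8$ except possibly at the last step. By (Q3), the kernel of $\Hm^3(K) \to \Hm^3(K_h)$ is therefore contained in $\{0, e_3(q_P)\}$.

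	The spinor norm of a hyperbolic form is surjective, so $P$ is trivial over $K_h$. Since $\Spin_m$ is a rational variety, $K_h(P)$ is purely transcendental over $K_h$. Hence a class that vanishes over $K(P)$ also vanishes over $K_h$.
\end{proof}

\section{Weyl-invariant forms and orthogonal sums}\label{sec:Weyl}
Let $G$ be a connected semisimple $k$-group, with maximal torus $T$, cocharacter lattice $Y$ and Weyl group $\mathrm{W}$. Denote by $\mathcal{Q}(G)$ the group of $\mathrm{W}$-invariant quadratic forms $Y \to \Z$. A $\mathrm{W}$-orbit $\Omega$ of characters of $T$ has sum zero, and it defines an element
\begin{equation}\label{eqn:Q-orbit}
	Q_\Omega(y) := \frac{1}{2} \sum_{\lambda \in \Omega} \lambda(y)^2
\end{equation}
of $\mathcal{Q}(G)$. Up to sign, this is the second Chern class of the orbit sum. Let $\Dec(G) \subset \mathcal{Q}(G)$ be the subgroup generated by all the $Q_\Omega$.

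Denote by $\Inv^3(G)$ the group of maps $\Hm^1(K, G) \to \Hm^3(K, \Q/\Z(2))$ that are functorial in $K$ and vanish on the trivial torsor. By (Q4), it contains the invariants of this kind with values in $\Hm^3(K)$.

\begin{theorem}\label{thm:Inv}
	\begin{enumerate}
		\item[(i)] There is an isomorphism
		\[ \theta_G: \Inv^3(G) \xrightarrow{\sim} \mathcal{Q}(G)/\Dec(G), \]
		compatible with pull-back along homomorphisms of semisimple groups.
		\item[(ii)] Choose an embedding $G \subset \GL(V)$, and let $E^{\mathrm{gen}}$ be the generic fibre of the $G$-torsor $\GL(V) \to \GL(V)/G$. An invariant with values in $\Hm^3(\,\cdot\,)$ that vanishes on $E^{\mathrm{gen}}$ is zero.
	\end{enumerate}
\end{theorem}
\begin{proof}
	Part (i) is Merkurjev's exact sequence and its functoriality \cite[Theorem 3.9 and Remark 3.10]{Me16a}. The adjacent terms of that sequence are cohomology groups of $k$ in positive degrees, which vanish here. Part (ii) is the detection of invariants on a versal torsor \cite[Part 1, \S 5 and Theorem 12.3]{GMS03}.
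\end{proof}

For a representation $M$ of $G$ and $y \in Y$, let $\Tr(y^2 | M) \in \Z$ be the sum of $\lambda(y)^2$ over the weights $\lambda$ of $M$, counted with multiplicity. Here is the form in which we use the trace form argument of \cite[\S 4]{Li25}.

\begin{proposition}\label{prop:blocks}
	Let $\rho: G \to \Spin_m$ be a homomorphism, with $m \geq 8$. Suppose that the underlying quadratic space is an orthogonal sum $M_1 \perp \cdots \perp M_s$ of $G$-stable subspaces. Then $\theta_G$ sends the invariant $E \mapsto e_3(q_{\rho_* E})$ to the class of
	\[ y \longmapsto \frac{1}{4} \sum_{i=1}^s \Tr(y^2 | M_i). \]
\end{proposition}
\begin{proof}
	The cocharacter lattice of $\Spin_m$ consists of the $x \in \Z^{m/2}$ with even coordinate sum. The root system is irreducible, so all invariant forms are proportional to
	\[ Q_0(x) := \frac{1}{2} \sum_j x_j^2 = \frac{1}{4} \Tr(x^2 | k^m). \]
	This form is integral and takes the value $1$ on coroots. Hence $\mathcal{Q}(\Spin_m) = \Z Q_0$. The weights of $k^m$ show that $2Q_0 \in \Dec(\Spin_m)$.

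	The invariant $P \mapsto e_3(q_P)$ of $\Spin_m$ is nonzero, as one sees on a form Witt equivalent to $\pf{t_1, t_2, t_3}$ over $k(t_1, t_2, t_3)$. By Theorem \ref{thm:Inv} (i), it must correspond to the class of $Q_0$. Now pull back along $\rho$, and compute the trace block by block.
\end{proof}

\section{The stabilizers and their invariants}\label{sec:groups}
Fix an $\F_2$-vector space $A$ of finite dimension at least $3$. Evaluation at the elements of $A^\bullet$ embeds $C := \Hom(A, \mu_2)$ into $\prod_{a \in A^\bullet} \mu_2$. Define the connected semisimple group
\[ G = G_A := \Big( \prod_{a \in A^\bullet} \SL_2 \Big) \Big/ C. \]

\begin{definition}
	A \emph{relation} is a subset $r \subset A^\bullet$ such that $\sum_{a \in r} a = 0$. The relations form an $\F_2$-vector space $R$ under symmetric difference.
\end{definition}

A non-empty relation has at least three elements. We also record that, for a subspace $U \subset A$,
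\begin{equation}\label{eqn:sum-subspace}
	\sum_{a \in U} a = 0 \quad \text{unless} \; \dim U = 1.
\end{equation}
In particular $U^\bullet \in R$ when $\dim U \geq 2$.

Take for $T$ the image of the diagonal torus. Use the coroots of the factors $\SL_2$ as a basis of $Y \otimes \Q$, and the dual basis for characters. Then
\begin{equation}\label{eqn:lattices}
	\begin{aligned}
		Y & = \left\{ y \in (\tfrac{1}{2}\Z)^{A^\bullet} : a \mapsto 2y_a \bmod 2 \; \text{extends to a linear form on} \; A \right\}, \\
		\mathrm{X}^*(T) & = \left\{ \lambda \in \Z^{A^\bullet} : \{a : \lambda_a \; \text{is odd}\} \in R \right\}.
	\end{aligned}
\end{equation}
The Weyl group acts by arbitrary sign changes of the coordinates.

Let $E$ be a $G$-torsor over $K$. For $a \in A^\bullet$, the $a$-th projection $G \to \PGL_2$ turns $E$ into a quaternion algebra $D_a$. Let $D_0$ be the split quaternion algebra. The norm form $n_a$ of $D_a$ is a $2$-fold Pfister form with $e_2(n_a) = [D_a]$.

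\begin{lemma}\label{lem:additive}
	The map $A \to \Hm^2(K)$, $a \mapsto [D_a]$, is additive. Consequently, for every $r \in R$ the Witt class $\phi_r(E) := \sum_{a \in r} n_a$ belongs to $I^3(K)$.
\end{lemma}
\begin{proof}
	Let $\delta(E) \in \Hm^2(K, C)$ be the obstruction to lifting $E$ to $\prod_a \SL_2$. By naturality of the connecting map, $[D_a]$ is the image of $\delta(E)$ under the evaluation $C \to \mu_2$ at $a$. This depends additively on $a$. It follows that $e_2(\phi_r(E)) = 0$ for $r \in R$, and (Q1) applies.
\end{proof}

\begin{definition}
	For $r \in R$, put $\xi_r(E) := e_3(\phi_r(E)) \in \Hm^3(K)$. For a subspace $U$ of dimension at least $2$, we abbreviate $\xi_{U^\bullet}$ to $\xi_U$.
\end{definition}

Since $2W(K) = 0$, the map $r \mapsto \xi_r(E)$ is $\F_2$-linear.

Let $M_a$ be the space of $2 \times 2$ matrices with the determinant form, on which $G$ acts by conjugation through the $a$-th projection. Its twist by $E$ is $n_a$. For a non-empty $r \in R$, the orthogonal sum of the $M_a$ with $a \in r$ gives a homomorphism
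\[ \rho_r: G \to \SO_{4|r|}. \]

\begin{lemma}\label{lem:lift}
	The homomorphism $\rho_r$ lifts to $\Spin_{4|r|}$, and $\theta_G(\xi_r)$ is the class of
	\[ Q_r(y) := 2 \sum_{a \in r} y_a^2. \]
\end{lemma}
\begin{proof}
	The weights of $M_a$ take the values $2y_a, -2y_a, 0, 0$ on $y$. Thus $\rho_r$ sends $y \in Y$ to the cocharacter of $\SO_{4|r|}$ with coordinates $(2y_a, 0)_{a \in r}$. As $r$ is a relation, \eqref{eqn:lattices} shows that the sum of these coordinates is even. Hence $Y$ maps into the cocharacter lattice of $\Spin_{4|r|}$. This means that the lift $\prod_a \SL_2 \to \Spin_{4|r|}$ factors through $G$.

	We have $4|r| \geq 12$ and $\Tr(y^2 | M_a) = 8 y_a^2$, so Proposition \ref{prop:blocks} gives the second assertion.
\end{proof}

\begin{proposition}\label{prop:independence}
	The linear map $r \mapsto \xi_r(E^{\mathrm{gen}})$ is injective on $R$.
\end{proposition}
\begin{proof}
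	Let $r \neq \emptyset$. By Theorem \ref{thm:Inv} and Lemma \ref{lem:lift}, it suffices to show that $Q_r \notin \Dec(G)$. This will follow from
	\begin{equation}\label{eqn:Dec}
		\Dec(G) \subset \bigoplus_{a \in A^\bullet} 4\Z \, y_a^2.
	\end{equation}

	Let $\lambda \in \mathrm{X}^*(T)$ have exactly $\ell \geq 1$ nonzero coordinates. Its orbit $\Omega$ has $2^\ell$ elements. The cross terms in \eqref{eqn:Q-orbit} cancel, leaving
	\[ Q_\Omega(y) = 2^{\ell - 1} \sum_a \lambda_a^2 y_a^2. \]
	If $\ell \geq 3$, every coefficient is divisible by $4$. If $\ell \leq 2$, the relation $\{a : \lambda_a \; \text{is odd}\}$ has at most two elements, so it is empty. Then every $\lambda_a^2$ is divisible by $4$. This proves \eqref{eqn:Dec}.
\end{proof}

\section{Residues}\label{sec:residues}
Keep $G = G_A$. Let $E$ be a $G$-torsor over $K$, and let $v$ be a valuation as in \S\ref{sec:forms}. By Lemma \ref{lem:additive},
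\[ A_v := \{ a \in A : \partial_v [D_a] = 0 \} \]
is a subspace of $A$.

\begin{proposition}\label{prop:residue}
	Let $U \subset A$ be a subspace with $\dim U \geq 3$. If $\dim(U \cap A_v) \neq 1$, then $\partial_v \xi_U(E) = 0$.
\end{proposition}
\begin{proof}
	We may assume $K = \kappa(\!(t)\!)$. By \eqref{eqn:Laurent} we can write
	\[ [D_a] = \beta_a + (t) \cup (x_a), \qquad \beta_a \in \Hm^2(\kappa), \quad x_a \in \kappa^\times/\kappa^{\times 2}. \]
	Both $a \mapsto \beta_a$ and $a \mapsto x_a$ are group homomorphisms, and the second has kernel $A_v$.

	We first describe the forms $n_a$. Every square class of $K$ is represented by $x$ or $tx$ with $x \in \kappa^\times$. Moreover $(tx, tz) \simeq (xz, tz)$, since $-1$ is a square. Therefore one of the following holds, with $x, z \in \kappa^\times$.
	\begin{itemize}
		\item $D_a \simeq (x, z)$. Then $a \in A_v$ and $n_a = \pf{x, z}$.
		\item $D_a \simeq (x, tz)$ and $x$ is not a square. Then $x_a = x$ and $a \notin A_v$. The identity $\pf{tz} = \pf{z} + \pf{t} + \pf{t, z}$ in $W(K)$ gives
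		\[ n_a = \pf{x, z} + \pf{t} \big( \pf{x_a} + \pf{x, z} \big). \]
	\end{itemize}
	In both cases put $\nu_a := \pf{x, z} \in I^2(\kappa)$, so that $e_2(\nu_a) = \beta_a$.

	Now sum over $a \in U$. Since $\pf{x_a} = 0$ for $a \in A_v$, we obtain
	\[ \phi_{U^\bullet}(E) = \phi' + \pf{t} \phi'', \qquad
	\phi' := \sum_{a \in U} \nu_a, \qquad
	\phi'' := \sum_{a \in U} \pf{x_a} + \sum_{a \in U \smallsetminus A_v} \nu_a. \]
	By \eqref{eqn:sum-subspace} we have $e_2(\phi') = 0$, so $\phi' \in I^3(\kappa)$. If $u_1, \ldots, u_d$ is a basis of $U$, then, as $|U|$ is even,
	\[ \sum_{a \in U} \pf{x_a} = \sum_{a \in U} \langle x_a \rangle = \pf{x_{u_1}, \ldots, x_{u_d}}. \]
	This lies in $I^3(\kappa)$ because $d \geq 3$. Hence $\phi'' \in I^2(\kappa)$, and
	\[ \xi_U(E) = e_3(\phi') + (t) \cup e_2(\phi''). \]
	It follows that
	\[ \partial_v \xi_U(E) = e_2(\phi'') = \sum_{a \in U \smallsetminus A_v} \beta_a = \beta_b, \qquad
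	b := \sum_{a \in U} a + \sum_{a \in U \cap A_v} a. \]
	Neither $U$ nor $U \cap A_v$ has dimension one, so $b = 0$ by \eqref{eqn:sum-subspace}.
\end{proof}

\section{Counterexamples to rationality}\label{sec:counterexamples}
Fix non-empty relations $r_1, \ldots, r_s \in R$, with $s \geq 1$, and a closed embedding $G \subset \GL(V)$. Let $m$ be an even integer such that
\begin{equation}\label{eqn:m}
	m \geq 4|r_j| + 2 \dim V \quad \text{for all} \; j.
\end{equation}
Define $\sigma_j: G \to \SO_m$ as the orthogonal sum of $\rho_{r_j}$, the hyperbolic representation $V \oplus V^*$, and hyperbolic planes with trivial action. It has the following properties.
\begin{itemize}
	\item It is a closed embedding, because of the summand $V$.
	\item It lifts to $\Spin_m$. Indeed, $\rho_{r_j}$ lifts by Lemma \ref{lem:lift}, and the action on $V \oplus V^*$ factors through the simply connected group $\SL(V)$.
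	\item Its twist by a $G$-torsor $E$ has Witt class $\phi_{r_j}(E)$, since the other summands remain hyperbolic after twisting.
\end{itemize}

Let $H$ be either $(\SO_m)^s$ or $(\Spin_m)^s$. Embed $G$ into $H$ by $(\sigma_1, \ldots, \sigma_s)$ or by its lift, and put
\[ X := H/G. \]
Let $E_X$ be the generic fibre of $H \to X$. It is a $G$-torsor over $k(X)$.

\begin{proposition}\label{prop:kernel}
	For $r \in R$, we have $\xi_r(E_X) = 0$ if and only if $r$ lies in the span of $r_1, \ldots, r_s$.
\end{proposition}
\begin{proof}
	The induced $H$-torsor $H \times^G H \to X$ has the section $hG \mapsto [h, h^{-1}]$. Hence the twist of every $\sigma_j$ by $E_X$ is hyperbolic, and $\xi_{r_j}(E_X) = 0$. This proves the ``if'' part.

	For the converse, put $H' := (\Spin_m)^s$ in both cases, and consider the quotient
	\[ Z := (\GL(V) \times H')/G \]
	by the diagonal action on the right. It has surjective morphisms
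	\[ \GL(V)/G \longleftarrow Z \longrightarrow X. \]
	The $G$-torsors $\GL(V) \to \GL(V)/G$ and $H \to X$ both pull back to $\GL(V) \times H' \to Z$. Thus $E^{\mathrm{gen}}$ and $E_X$ become isomorphic over $k(Z)$.

	Put $K := k(\GL(V)/G)$. The generic fibre of $Z \to \GL(V)/G$ is the $H'$-torsor induced from $E^{\mathrm{gen}}$. It is a product $P_1 \times \cdots \times P_s$ of $\Spin_m$-torsors with $e_3(q_{P_j}) = \xi_{r_j}(E^{\mathrm{gen}})$. Put $K_j := K(P_1 \times \cdots \times P_j)$, so that $K_0 = K$ and $K_s = k(Z)$.

	Suppose that $\alpha \in \Hm^3(K)$ vanishes over $K_j$, with $j \geq 1$. By Lemma \ref{lem:kernel}, either $\alpha$ or $\alpha + \xi_{r_j}(E^{\mathrm{gen}})$ vanishes over $K_{j-1}$. By induction, every class in the kernel of $\Hm^3(K) \to \Hm^3(k(Z))$ is a linear combination of the $\xi_{r_j}(E^{\mathrm{gen}})$.

	If $\xi_r(E_X) = 0$, then $\xi_r(E^{\mathrm{gen}})$ lies in this kernel. Proposition \ref{prop:independence} now shows that $r$ is a linear combination of the $r_j$.
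\end{proof}

\begin{theorem}\label{thm:main}
	Let $U_1, \ldots, U_s$ be proper subspaces of $A$ such that
	\[ \dim U_j \geq 3 \; \text{for all} \; j, \qquad U_1 \cap \cdots \cap U_s = 0. \]
	Form $X = H/G_A$ as above, using the relations $r_j := A \smallsetminus U_j$. Then $\xi_A(E_X)$ is a nonzero element of $\Hm^3_{\nr}(k(X))$. In particular, $X$ is not retract rational, and so it is neither stably rational nor rational.
\end{theorem}
\begin{proof}
	The set $r_j$ is the sum of $A^\bullet$ and $U_j^\bullet$ in $R$, so it is indeed a non-empty relation. By Proposition \ref{prop:kernel},
	\[ \xi := \xi_A(E_X) = \xi_{U_1}(E_X) = \cdots = \xi_{U_s}(E_X). \]

	Each $r_j$ has even cardinality, hence so does every element of their span. The cardinality of $A^\bullet$ is odd. Therefore $\xi \neq 0$, again by Proposition \ref{prop:kernel}.

	Let $v$ be a discrete valuation of $k(X)$, trivial on $k$. If $\dim A_v \neq 1$, then $\partial_v \xi = 0$ by Proposition \ref{prop:residue} with $U = A$. If $\dim A_v = 1$, some $U_j$ does not contain the line $A_v$. Then $U_j \cap A_v = 0$, and $\partial_v \xi = 0$ by Proposition \ref{prop:residue} with $U = U_j$. Thus $\xi$ is unramified.
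\end{proof}

\begin{corollary}\label{cor:examples}
	Let $m$ be even and sufficiently large, and let $S$ be $\SO_m$ or $\Spin_m$. There are closed embeddings
	\[ \SL_2^{63}/\mu_2^6 \hookrightarrow S^2 \qquad \text{and} \qquad \SL_2^{15}/\mu_2^4 \hookrightarrow S^4 \]
	whose quotients have nonzero $\Hm^3_{\nr}$, and hence are not retract rational.
\end{corollary}
\begin{proof}
	For the first, take $A = U_1 \oplus U_2$ with $\dim U_1 = \dim U_2 = 3$. For the second, take $A = \F_2^4$ with its four coordinate hyperplanes.
\end{proof}

\begin{remark}
	The groups are split, and $V$ can be chosen over the prime field. The examples are then defined over every field of characteristic different from $2$, and they remain non-rational over all its extensions. We have not tried to minimize their dimension.
\end{remark}

\section{On algebraic cycles}\label{sec:cycles}
Take $k = \CC$. For a smooth connected projective variety $\overline{X}$, let $Z^4(\overline{X})$ be the group of integral Hodge classes of degree $4$, modulo the classes of algebraic cycles. Colliot-Th\'el\`ene and Voisin \cite[Th\'eor\`eme 1.1]{CV12} proved that
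\begin{equation}\label{eqn:CV}
	\Hm^3_{\nr}(\CC(\overline{X}), \Q/\Z(2)) \simeq Z^4(\overline{X})
\end{equation}
whenever $\mathrm{CH}_0(\overline{X})$ is supported on a surface.

\begin{corollary}\label{cor:Hodge}
	Let $X$ be as in Theorem \ref{thm:main}, and let $\overline{X}$ be a smooth projective variety birational to $X$. Then $\overline{X}$ carries a non-algebraic integral Hodge class of degree $4$ whose double is algebraic.
\end{corollary}
\begin{proof}
	Since $\overline{X}$ is unirational, $\mathrm{CH}_0(\overline{X})$ is supported on a point. By Theorem \ref{thm:main} and (Q4), the left side of \eqref{eqn:CV} contains an element of order two.
\end{proof}

\end{document}
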